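\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\title{Compactly supported stationary Euler flows\\ for arbitrary Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newcommand{\ol}{\overline}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
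\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{{\mathfrak m}}
\begin{document}

\maketitle

\begin{abstract}
\noindent
We prove that every closed oriented Riemannian $3$-manifold carries
smooth nonzero stationary solutions of the Euler equations supported in
arbitrarily small solid tori. Neither symmetry nor genericity of the
metric is required. The solutions have nonconstant Bernoulli function, so
the integrable case of Arnold's structure theorem occurs for every metric.
In particular, there is no metric for which all stationary solutions are
curl eigenfields, or for which all nonzero ones have a hyperbolic zero or
periodic orbit.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M$ be a closed oriented $3$-manifold with a Riemannian metric $g$ and
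a volume form $\mu$, for instance the Riemannian one. A vector field $X$
describes a stationary flow of an ideal fluid on $M$, with pressure $P$, if
it satisfies the {\em stationary Euler equations}
\begin{equation}\label{eq:euler}
   \nabla_XX=-\nabla P,\qquad L_X\mu=0.
\end{equation}
In terms of the {\em Bernoulli function} $h:=P+|X|^2/2$, the first equation
reads $i_Xd(i_Xg)=-dh$. Throughout, smooth means $C^\infty$.

Since the work of Arnold~\cite{Arn66,AK98} one distinguishes two kinds of
solutions. Those with constant $h$ include the eigenfields of the curl
operator, and they exist for every metric by spectral theory. If $h$ is
nonconstant, then its regular level sets are invariant $2$-tori with linear
flow. The known solutions of this second kind require a special metric: it
has local symmetries, or it is chosen to fit the vector field, as in the work of
Cieliebak and Volkov~\cite{CV17} and in~\cite{Car,CDP}. For a prescribed
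metric, each torus with rational slope imposes infinitely many
compatibility conditions, which led Grad~\cite{Gr67} to doubt the existence
of such solutions in the absence of symmetry. To our knowledge, it has not
been known whether a generic metric admits any smooth stationary solution
other than curl eigenfields. We show that solutions of the second kind
exist for {\em every} metric.

To state the result, let $D\subset\R^2$ be a closed disk around the origin,
with Cartesian coordinates $(x,y)$ and polar coordinates $(r,\theta)$. For
$\delta>0$ let $z$ be the coordinate on $S^1:=\R/\frac{2\pi}{\delta}\Z$, and
set
$$
   N:=D\times S^1,\qquad \psi:=r^2/2,\qquad V:=\p_\theta+\p_z,\qquad
   \mu_0:=dx\wedge dy\wedge dz.
$$
Thus $V$ has the same slope $\delta$ on all the tori $\{\psi={\rm const}\}$.

\begin{thm}\label{thm:main}
There exist a disk $D$, a number $\delta_0>0$, and a smooth function
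$\sigma=\sigma(\psi)$, positive in the interior of $D$ and with $\sqrt\sigma$
vanishing to infinite order on $\p D$, such that the following holds for
almost every $\delta\in(0,\delta_0)$.

Let $M$ be a closed oriented $3$-manifold with any smooth metric $g$ and
volume form $\mu$. Then for each sufficiently small $\eps>0$ there is an
embedding $\Phi:N\to M$, with $\Phi^*\mu=\eps^3\mu_0$ and image of diameter
$O(\eps)$, such that
$$
   X:=\Phi_*(\sqrt\sigma\,V),
$$
extended by zero, is a smooth solution of~\eqref{eq:euler}. In the interior
of $N$, the Bernoulli function $h\circ\Phi$ is a function of $\psi$ with
negative derivative.
\end{thm}

We now list some consequences and compare the theorem with earlier work.
\medskip

(1) In Euclidean space, smooth compactly supported solutions were
discovered by Gavrilov~\cite{Gav19}; see also~\cite{CLV19}. Further examples
are the piecewise smooth ones in~\cite{DEP} and the recent smooth ones of
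Enciso and Fern\'andez~\cite{EF26}. All these constructions use rotational
symmetry to reduce~\eqref{eq:euler} to a problem in two variables.
Theorem~\ref{thm:main} extends Gavrilov's theorem to all closed Riemannian
$3$-manifolds, where no such reduction is available.
\medskip

(2) By~\cite{CV17}, a nowhere vanishing solution with nonconstant real
analytic Bernoulli function can exist only on a union of Seifert manifolds
glued along tori. For smooth solutions with zeroes there is no obstruction
at all, be it topological or geometric. Moreover, irrational linear flows on
the $2$-torus are orbit equivalent only if their slopes are related by
$GL(2,\Z)$. Hence we obtain

\begin{cor}\label{cor:many}
Every closed oriented Riemannian $3$-manifold carries uncountably many smooth
stationary Euler flows with nonconstant Bernoulli function, no two of which
are topologically orbit equivalent.
\end{cor}

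By contrast, a generic metric has up to scaling only countably many curl
eigenfields with nonzero eigenvalue~\cite{EG05}.
\medskip

(3) For a generic metric, each of these eigenfields has a hyperbolic zero or
periodic orbit, which makes it linearly unstable. This is due to Etnyre and
Ghrist~\cite{EG05} for the $3$-torus, and to Cieliebak and
Volkov~\cite{CV17} for all manifolds other than lens spaces. In~\cite{CV17}
the hope is expressed that similar results hold for more general stationary
solutions. The vector field in Theorem~\ref{thm:main} vanishes to infinite
order at its zeroes, and its only periodic orbit is elliptic. This gives

\begin{cor}\label{cor:hyp}
Every closed oriented Riemannian $3$-manifold carries a nonzero smooth
stationary Euler flow without hyperbolic zeroes or hyperbolic periodic
orbits.
\end{cor}

So a generic instability theorem for all stationary solutions would need a
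different mechanism. We make no claim on the stability of our solutions.
\medskip

(4) Equations~\eqref{eq:euler} also describe magnetohydrostatic equilibria,
with magnetic field $X$ and plasma pressure $-h$. Counterexamples to Grad's
conjecture in Euclidean space were recently found
in~\cite{GLT26,La26,EPP26}; they live on solid tori which are constructed
together with the solution. Theorem~\ref{thm:main} gives equilibria with
nested pressure surfaces which extend smoothly to the whole manifold, in an
arbitrarily prescribed ambient geometry.
\medskip

(5) In the generality of Theorem~\ref{thm:main} the position of the support
cannot be prescribed. Indeed, consider a closed ball in $\R^3\setminus\{0\}$
with the Euclidean metric, and let $\mu$ be the Euclidean volume form
divided by $|Z|^3$, where $Z$ is the position vector field. Then $L_Z\mu=0$,
so a solution supported in this ball satisfies
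$0=\int\la\nabla_XX+\nabla P,Z\ra\mu=-\int|X|^2\mu$.
\medskip

In the proof of Theorem~\ref{thm:main} we keep the vector field
$\sqrt\sigma\,V$ fixed and solve for the embedding. Since the slope is constant
and Diophantine, no torus is resonant. The equations are set up in
Section~\ref{sec:setup}. In Section~\ref{sec:linear} we show that a solution
whose second variation of the energy is positive up to finitely many
directions persists under all perturbations of the metric, modulo a finite
dimensional obstruction. The main point here is an estimate without the
weight $\sigma$ at the boundary of the support, where the equations
degenerate. In Sections~\ref{sec:tube} and~\ref{sec:ring} we bend a straight
tube into a Euclidean ring whose only obstructions come from the Euclidean
motions. In Section~\ref{sec:proof} we place a small copy of this ring in
$M$, and we remove the obstructions by minimizing the energy over its position
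and direction.

Several ingredients have been used before. The variational description of
equilibria is due to Kruskal and Kulsrud~\cite{KK58} and to Arnold, and the
energy of uniformly twisted tubes was studied by Chui and
Moffatt~\cite{CM95}. The second variation is that of the energy
principle~\cite{BFKK58}, and its reduction to one variable for a straight tube
follows Newcomb~\cite{Ne60}. Resonances have been circumvented by means of
closed field lines~\cite{Lo70}, Diophantine interfaces~\cite{BL96}, and, in
formal expansions, low shear~\cite{We14}. Bending a tube by a Nash--Moser
argument in Lagrangian coordinates appears in~\cite{GLT26}. The final step is
modelled on the construction of small constant mean curvature spheres by
Pacard and Xu~\cite{PX09}.

\section{The equations for the embedding}\label{sec:setup}

We write $D=\{\psi\le\psi_1\}$ and $t:=\psi_1-\psi$. A prime denotes the
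derivative with respect to $\psi$. Divergences and integrals on $N$ refer to
$\mu_0=d\psi\wedge d\theta\wedge dz$.
\medskip

{\bf The profile. }
We first choose $\psi_1$ and $\sigma$, once and for all.

\begin{lemma}\label{lem:profile}
There exist $\psi_1>0$ and a smooth function $w$ on $[0,\psi_1]$, positive on
$[0,\psi_1)$ and equal to $t^4$ near $\psi_1$, such that $w$ and
$\sigma(\psi):=\exp(-\int_0^\psi 1/w)$ satisfy
\begin{equation}\label{eq:profile}
   4w<1+2\psi,\qquad \int_0^{\psi_1}\sigma\,(1-\psi)\,d\psi=0.
\end{equation}
\end{lemma}

\begin{proof}
The borderline choice $4w=1+2\psi$ gives $\sigma=(1+2\psi)^{-2}$ and
$\int_0^\infty\sigma(1-\psi)=-\infty$. So for large $\psi_1$ there is a function $w$ which
makes the integral negative and satisfies all other conditions. If instead
$w<1/4$, then $\int\sigma\psi<-\int\sigma'\psi=\int\sigma$ and the integral is
positive. Now interpolate linearly between the two functions $1/w$.
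\end{proof}

Note that $\sigma'=-\sigma/w$, and that all positive powers of $\sigma$ vanish to
infinite order at $\psi_1$.

\begin{lemma}\label{lem:ode}
For $f\in C^\infty([\psi_0,\psi_1])$, the unique bounded solution
$v=\sigma^{-1}\int_\psi^{\psi_1}\sigma f/w$ of $v-wv'=f$ is smooth on
$[\psi_0,\psi_1]$, and $\|v\|_{C^j}\le C_j\|f\|_{C^j}$.
\end{lemma}

\begin{proof}
Clearly $|v|\le\max|f|$. Integration by parts gives
$v'=(\sigma w)^{-1}\int_\psi^{\psi_1}\sigma f'$. Near $\psi_1$ this is the formula
for $v$ with $(\sigma,w,f)$ replaced by $(\sigma w,\frac{w}{1-w'},\frac{f'}{1-w'})$.
The new functions again satisfy $\sigma'=-\sigma/w$, with $w/t^4$ smooth and
positive, so the argument can be iterated.
\end{proof}

{\bf Averaging. }
The $2$-torus acts on $N$ by rotations of $D$ and translations in $z$. We
denote by $\bar a$ the average of a tensor field $a$ under this action. Smooth
invariant functions are smooth functions of $\psi$, and smooth invariant
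$1$-forms are combinations of $d\psi$, $\psi\,d\theta$, $dz$ with such
coefficients.

Suppose that $\delta$ is {\em Diophantine}, i.e.,
$|m+n\delta|\ge c(|m|+|n|)^{-C}$ for some $c,C>0$ and all integers
$(m,n)\ne(0,0)$. Division of the Fourier components by $i(m+n\delta)$ then
defines an operator $K$ on smooth tensor fields with
$$
   L_VKa=KL_Va=a-\bar a,\qquad \ol{Ka}=0.
$$
It loses a fixed number of derivatives, and it commutes with $d$ and with
multiplication and contraction by invariant tensors. On $z$-invariant tensor
fields, $K$ is defined for every $\delta$ and does not depend on it. We will
work either in the {\em general setting}, where $\delta$ is Diophantine, or
in the {\em invariant setting}, where all objects are $z$-invariant and the
length of $S^1$ plays no role.
\medskip

{\bf The equations. }
Let $\wt N:=\wt D\times S^1$ for a larger closed disk $\wt D$, and let $g,\mu$
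be a metric and a volume form on $\wt N$. Our unknowns are an embedding
$\phi:N\to\wt N$ close to the inclusion, a function $\kappa$ on $N$, and an
auxiliary potential $W:\wt N\to\R$. (In the invariant setting $\phi$ commutes
with translations in $z$.) Set $G:=\phi^*g$, $\xi^\flat:=i_\xi G$,
$\lambda:=V^\flat$, and
\begin{equation}\label{eq:FJ}
   F:=L_V\lambda-d\bigl(\tfrac12\lambda(V)+w\kappa+W\circ\phi\bigr)+\kappa\,d\psi,
   \qquad J:=\log\frac{\phi^*\mu}{\mu_0}.
\end{equation}
With $P:=-\sigma w\kappa$ and the covariant derivative of $G$ we have
\begin{equation}\label{eq:force}
   \sigma F=\sigma(\nabla_VV)^\flat+dP-\sigma\,d(W\circ\phi).
\end{equation}
We call $(\phi,\kappa)$ a {\em solution} if $F=J=0$ holds with $W=0$. In this
case $\phi_*(\sqrt\sigma V)$ and $P\circ\phi^{-1}$, extended by zero, are smooth
and satisfy~\eqref{eq:euler}.

\begin{example}\label{ex:tube}
For the Euclidean metric and volume form and the inclusion $\phi$ we have
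$\lambda=2\psi\,d\theta+dz$, and $F=0$ becomes $\kappa-(w\kappa)'=1$. This is
solved by $\kappa_0:=(\sigma w)^{-1}\int_\psi^{\psi_1}\sigma$. The function
$\kappa_0$ is smooth, being the derivative of $v$ in Lemma~\ref{lem:ode} for
$f=\psi$, and $\kappa_0(\psi_1)=1$. We call this solution the {\em straight
tube}.
\end{example}

To a vector field $\xi$ on $N$ we associate
$$
   \eta:=[V,\xi],\qquad u:=d\psi(\xi),\qquad U(\xi):=(\eta,u).
$$
Then $d\psi(\eta)=Vu$ and $\bar\eta=0$. If $\dv\xi=0$, then also $\dv\eta=0$ and
$\bar u=0$, and we set
$$
   \la W,U(\xi)\ra:=\int_N\sigma\,\xi(W\circ\phi)=\int_N\frac\sigma w\,u\,(W\circ\phi).
$$
No boundary condition is imposed on $\xi$, because $\sigma$ vanishes on $\p N$.
Evaluating~\eqref{eq:force} on $\xi$ and integrating by parts, we find
\begin{equation}\label{eq:virial}
   \frac12\int_N\sigma\,(L_\xi G)(V,V)=-\la W,U(\xi)\ra
   \qquad\text{if }F=0\text{ and }\dv\xi=0.
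\end{equation}

{\bf Linearization. }
Write $d\bar\lambda=d\psi\wedge\beta$ with
$\beta=\beta_1(\psi)d\theta+\beta_2(\psi)dz$, and set
$b:=\beta+dK\kappa$ and $\kappa_1:=(1-w')\kappa$. Applying $dK$ to the definition of $F$
gives
\begin{equation}\label{eq:dlambda}
   d\lambda=d\psi\wedge b+dKF.
\end{equation}
For a vector field $\xi$ and a function $q$ we define
\begin{equation}\label{eq:L}
   \cL(\xi,q):=L_V(\eta^\flat+ub)-dp+\bigl(q+\bar\kappa'u-b(\eta)\bigr)d\psi,
   \qquad p:=wq+\kappa_1u.
\end{equation}
The form $\beta$ is singular on the core $\{r=0\}$, but the terms containing
it add up to $i_\eta d\bar\lambda$. So $\cL$ has smooth coefficients on all
of $N$.

\begin{lemma}\label{lem:lin}
The derivatives of $F$ and $J$ in the direction $\dot\phi=d\phi(\xi)$,
$\dot\kappa=\xi\kappa+q$, $\dot W$ are
$$
   \dot F=\cL(\xi,q)-d(\dot W\circ\phi)+L_\xi F+i_\eta dKF,\qquad
   \dot J=\dv\xi+\xi J.
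$$
\end{lemma}

\begin{proof}
The second formula is clear. From $\dot G=L_\xi G$ we get
$\dot\lambda=L_\xi\lambda+\eta^\flat$ and
$\dot\lambda(V)=\xi(\lambda(V))+2\lambda(\eta)$. Moreover,
$w\dot\kappa=\xi(w\kappa)+wq-w'\kappa u$ and
$\dot\kappa\,d\psi=L_\xi(\kappa\,d\psi)+q\,d\psi-\kappa\,du$. Since
$[L_V,L_\xi]=L_\eta$, this yields
$$
   \dot F-L_\xi F+d(\dot W\circ\phi)
   =L_V(\eta^\flat)+i_\eta d\lambda+u\,d\kappa+q\,d\psi-dp.
$$
By~\eqref{eq:dlambda} and $L_Vb=d\kappa-\bar\kappa'd\psi$ we have
$$
   i_\eta d\lambda+u\,d\kappa=L_V(ub)+\bigl(\bar\kappa'u-b(\eta)\bigr)d\psi+i_\eta dKF.
   \qedhere
$$
\end{proof}

{\bf The second variation. }
Let $\xi,\wt\xi$ be divergence free, $U=U(\xi)$ and $\wt U=U(\wt\xi)$.
Integration by parts shows that $-\int_N\sigma\cL(\xi,q)(\wt\xi)$ is
independent of $q$ and equals
\begin{equation}\label{eq:B}
   B(U,\wt U):=\int_N\sigma\Bigl(G(\eta,\wt\eta)+u\,b(\wt\eta)+\wt u\,b(\eta)
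   +\bigl(\frac{\kappa_1}{w}-\bar\kappa'\bigr)u\wt u\Bigr).
\end{equation}
Let $H$ be the completion of the space of these pairs $U(\xi)$ in the norm
$$
   \|U\|^2:=\int_N\sigma\bigl(|\eta|^2+u^2/w\bigr).
$$
To deal with the singularity of $b$, fix a cutoff function $\zeta(\psi)$ equal
to $1$ near $0$ and to $0$ near $\psi_1$, and put $\vartheta:=d\theta-dz$. The form
$b_1:=b-\beta_1(0)\zeta^2\sigma^{-1}\vartheta$ is smooth on $N$. Let $B_1$ be
given by~\eqref{eq:B} with $b_1$ in place of $b$.

\begin{lemma}\label{lem:hel}
We have $B(U,\wt U)=B_1(U,\wt U)+\beta_1(0)(\mathcal SU,\wt U)_{L^2}$ for a fixed
pseudodifferential operator $\mathcal S$ of order $-1$ whose kernel has compact
support in $\mathring N\times\mathring N$. In particular, $B$ extends to a
bounded symmetric form on $H$, which depends norm continuously on finitely
many derivatives of $(g,\phi,\kappa)$.
\end{lemma}

\begin{proof}
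Note that $i_V\mu_0=d\psi\wedge\vartheta$. The $1$-form
$A:=\zeta\,i_\xi i_V\mu_0$ satisfies $A(V)=0$ and $dA=-i_Y\mu_0$ with
$Y:=\zeta\eta-\zeta'uV$. Integrating by parts along $V$ we get
$$
   \int_N\zeta^2\bigl(u\,\vartheta(\wt\eta)+\wt u\,\vartheta(\eta)\bigr)
   =\int_N\zeta A(\wt\eta)=\int_NA(\wt Y)=-\int_NA\wedge d\wt A.
$$
By Stokes' theorem we may replace $A$ in the last integral by any primitive
of $dA$. We embed $N$ in $\R^3$ and take the Biot--Savart primitive, which is
obtained from $Y$ by an operator of order $-1$.
\end{proof}

We call a form {\em essentially coercive} if it is coercive on a closed
subspace of finite codimension. This is an open condition, and it is
preserved by compact perturbations. A solution is called {\em regular} if
$\kappa>0$ on $\p N$ and $B$ is essentially coercive on $H$. Then $\ker B$ is
finite dimensional. Its nonzero elements have $u\ne0$, since
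$B(U,U)=\int\sigma G(\eta,\eta)$ when $u=0$. So there is a space $\cW$ of smooth
functions on $\wt N$ such that the pairing $\la\ ,\ \ra$ between $\cW$ and $\ker B$
is nondegenerate.

\begin{prop}\label{prop:persist}
In either setting, consider a regular solution for some metric and volume
form, and a space $\cW$ as above. Then for all nearby $(g,\mu)$ the equations
$F=J=0$ are satisfied by a triple $(\phi,\kappa,W)$ with $W\in\cW$. It depends
smoothly on $(g,\mu)$ in the $C^\infty$ topology, and for the original metric
and volume form it is the given solution with $W=0$.
\end{prop}

\section{Solution of the linearized equations}\label{sec:linear}

This section contains the proof of Proposition~\ref{prop:persist}. We work in
the general setting. The invariant setting is treated in the same way,
with any Diophantine $\delta$ and all function spaces replaced by their
$z$-invariant parts.

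The forms $F$ and $\cL(\xi,q)$, as well as all exact forms, belong to
$$
   \cY:=\{f\in\Omega^1(N)\mid \bar f=f_0(\psi)d\psi\text{ for some }f_0\}.
$$
We write $\fm:=(g,\phi,\kappa)$ and denote $C^j$-norms by $\|\ \|_j$.

\begin{prop}\label{prop:linear}
For $\fm$ near the given regular solution, $f\in\cY$ and $\ell\in\cW^*$, there
are unique $\xi,q$, smooth on $N$, and $\dot W\in\cW$ with
$$
   \cL(\xi,q)-d(\dot W\circ\phi)=f,\qquad \dv\xi=0,\qquad\bar\xi=0,\qquad
   \la\,\cdot\,,U(\xi)\ra=\ell.
$$
For some fixed $s$ and all $j$ they satisfy
$\|\xi\|_j+\|q\|_j+|\dot W|\lesssim T_{j+s}$, where
$$
   T_j:=\|f\|_{j+s}+(1+\|\fm\|_{j+s})(\|f\|_s+|\ell|).
$$
\end{prop}

Here and below, implicit constants may depend on $j$ but not on $\fm,f,\ell$.
We take $s$ large and let $\fm$ vary in a $C^s$-small neighbourhood. The usual
interpolation inequalities then give the following rule.
\begin{itemize}
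\item[(T)] The product of $T_{j-i}$ with a derivative of order at most $i+s_0$
of one of the coefficients $G,b_1,\beta_1,\kappa_1,\bar\kappa'$ is $\lesssim T_j$.
\end{itemize}
In this rule $0\le i\le j$, and $s_0$ is any number fixed before choosing $s$.
\medskip

{\bf Weak solutions. }
Since $f=L_VKf+f_0d\psi$ and elements of $H$ have $\bar u=0$, the weak form of
the problem is to find $(U,\dot W)\in H\times\cW$ with
\begin{equation}\label{eq:weak}
   B(U,\wt U)+\la\dot W,\wt U\ra=\int_N\sigma\,(Kf)(\wt\eta)\quad
   \text{for all }\wt U\in H,\qquad \la\,\cdot\,,U\ra=\ell.
\end{equation}
The left hand sides define a self-adjoint Fredholm operator on $H\times\cW$.
At the given solution it is injective: testing the homogeneous problem with
$\wt U\in\ker B$ gives $\dot W=0$, hence $U\in\ker B$, hence $U=0$. So it is
uniformly invertible for nearby $\fm$, and~\eqref{eq:weak} has a unique
solution, with $\|U\|+|\dot W|\lesssim T_0$.

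This proves uniqueness in Proposition~\ref{prop:linear}, because $\xi=K\eta$
and $\sigma\cL(0,q)=-d(\sigma wq)$. For existence we have to show that $U$ is
smooth. From now on we absorb $d(\dot W\circ\phi)$ into $f$; we still have
$\|Kf\|_j+\|f_0\|_j\lesssim T_j$.
\medskip

{\bf Estimates in the interior. }

\begin{lemma}\label{lem:interior}
For each compact domain $N_1\subset\mathring N$ and all $j$ we have
$\|U\|_{H^j(N_1)}\lesssim T_j$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being known. Give $\R^2\times S^1$ the
flat metric for which $x_1+ix_2:=e^{-iz}(x+iy)$ and $z$ are local Cartesian
coordinates. In these coordinates $V=\p_z$ and $\psi=(x_1^2+x_2^2)/2$, the
volume form is $\mu_0$, and the torus acts by isometries. Let $\Delta$ be the
Laplacian of this metric, acting componentwise on vector fields.

Let $\zeta(\psi)$ be a cutoff function with support in $\mathring N$. For
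$0<\eps\le1$ put $\chi(\tau):=(1+\tau)^{j/2}e^{-\eps\tau}$, $\chi_1:=d\chi/d\tau$, and
$\cP:=\zeta\chi(-\Delta)\zeta$. The operators $\cP$ are symmetric and smoothing,
commute with the torus action, and form a bounded family of
pseudodifferential operators of order $j$. All orders below are uniform in
$\eps$. If $\dv\xi=0$, then $[x_i,\chi(-\Delta)]=2\chi_1(-\Delta)\p_i$ gives
\begin{align*}
   d\psi\bigl(\chi(-\Delta)\zeta\xi\bigr)
   &=\chi(-\Delta)(\zeta u)+2\chi_1(-\Delta)\bigl(\zeta'u-\zeta\,dz(\eta)\bigr),\\
   \dv\cP\xi&=\zeta'\,d\psi\bigl(\chi(-\Delta)\zeta\xi\bigr)+\zeta\chi(-\Delta)(\zeta'u).
\end{align*}
Thus $d\psi(\cP\xi)-\cP u$ and $\dv\cP\xi$ are obtained from $U(\xi)$ by
operators of orders $j-2$ and $j$, and they have average zero. The second
formula, applied to $\eta$ in place of $\xi$, shows that
$V(\dv\cP\xi)=\dv\cP\eta$ is of order $j$ in $U(\xi)$ as well.

Let $\zeta_1(\psi)$ be another such cutoff function, equal to $1$ near
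${\rm supp}\,\zeta$, and let $\Delta^{-1}$ be the Dirichlet inverse on $N$. For a
function $v$ supported in ${\rm supp}\,\zeta$ with $\bar v=0$, the vector field
$$
   \cB v:=\zeta_1\nabla\Delta^{-1}v-K\bigl(\zeta_1'\,d\psi(\nabla\Delta^{-1}v)\bigr)V
$$
has divergence $v$. The second term is smoothing, so $\cB$ has order $-1$,
and $\cB$ commutes with the torus action. It follows that
$\cT U(\xi):=U(\cP\xi-\cB\,\dv\cP\xi)$ defines an operator $\cT:H\to H$ of the form
$\cT=\cP+\cR$, where $\cR$ has order $j-1$ and compactly supported kernel.

By essential coercivity, and by approximation of the functionals defining the
coercive subspace, there are finitely many smooth pairs $U_i$ with compact
support in $\mathring N$ such that for all $\fm$ under consideration
$$
   \|\wt U\|^2\lesssim B(\wt U,\wt U)+\sum_i(\wt U,U_i)_{L^2}^2,\qquad\wt U\in H.
$$
We apply this to $\wt U=\cT U$. The sum is $\lesssim T_0^2$. By
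Lemma~\ref{lem:hel} we have $B=(\cA\,\cdot,\cdot)_{L^2}$, where $\cA$ is a matrix
valued function plus $\beta_1(0)\mathcal S$. Hence
$$
   B(\cT U,\cT U)=B(U,\cT^2U)+\bigl(([\cA,\cP]+\cA\cR-\cR^*\cA)U,\cT U\bigr)_{L^2}.
$$
The first term on the right is $\lesssim T_j\|\cT U\|$ by~\eqref{eq:weak}. The
operator in the second term has order $j-1$. More precisely, write $\cP$ and
$\cR$ as sums of operators of order $1$ and $0$, respectively, composed with at
most $j-1$ derivatives. The Leibniz rule, the induction hypothesis on a larger
domain and (T) then bound the second term by $T_j\|\cT U\|$ as well. Therefore
$\|\cT U\|\lesssim T_j$, and so $\|\cP U\|_{L^2}\lesssim T_j$. Letting $\eps\to0$ and
using ellipticity of $(1-\Delta)^{j/2}$ we get $\|\zeta^2U\|_{H^j}\lesssim T_j$.
\end{proof}

Thus $\xi:=K\eta$ is smooth and divergence free on $\mathring N$, with
$\bar\xi=0$ and $U(\xi)=U$. By~\eqref{eq:weak}, the $1$-form
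$\sigma\bigl(\cL(\xi,-\kappa_1u/w)-f\bigr)$ annihilates all compactly supported
divergence free vector fields. By de Rham's theorem it equals $d(\sigma p)$ for
a smooth function $p$ on $\mathring N$, unique up to a multiple of $1/\sigma$.
With $q:=(p-\kappa_1u)/w$ we obtain $\cL(\xi,q)=f$ on $\mathring N$.
\medskip

{\bf Estimates near the boundary. }
On a collar of $\p N$ we use the coordinates $(\psi,\theta,z)$. With
$\alpha:=\eta^\flat+ub-Kf$ and $a:=\bar\kappa'u-b(\eta)-f_0$, the equation reads
\begin{equation}\label{eq:collar}
   L_V\alpha-dp+(q+a)d\psi=0,\qquad p=wq+\kappa_1u.
\end{equation}
Its components along and across the tori $T=\{\psi={\rm const}\}$ give
\begin{equation}\label{eq:comp}
   (\alpha-\bar\alpha)|_T=dKp|_T,\qquad p-\bar p=(\alpha-\bar\alpha)(V),\qquad
   q=\p_\psi p-V\bigl(\alpha(\p_\psi)\bigr)-a.
\end{equation}
For a multi-index $\nu$ in all three variables we write $v_\nu:=\p^\nu v$. These
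derivatives commute with $L_V$, $d$, ${\rm div}$ and averaging. In the rest of
this section $|v|$ denotes the $L^2$-norm over $T$ with respect to
$d\theta\,dz$, which is a function of $\psi$. We put
$|v|_j^2:=\sum_{|\nu|=j}|v_\nu|^2$ and $|v|_{-1}:=0$.

\begin{lemma}\label{lem:boundary}
On the collar we have, for all $j\ge0$,
$$
   \int\bigl(w|\eta|_j^2+|u|_j^2+|\eta|_{j-1}^2\bigr)d\psi\lesssim T_j^2.
$$
\end{lemma}

\begin{proof}
Assume the assertion for all indices smaller than $j$. By
Lemma~\ref{lem:interior} we may restrict to a collar $\{t\le t_j\}$, where
$t_j$ is small depending only on $j$. There $w=t^4$, and $\kappa_1$ has a
positive lower bound. We set
$$
   \cD:=w|\eta|_j^2+|u|_j^2.
$$
The letter $E$ stands for any nonnegative function of $\psi$ with
$\int E^2d\psi\lesssim T_j^2$. By the induction hypothesis, this applies to
$t^2|\eta|_{j-1}$, to $|\eta|_i$ for $i\le j-2$, and to $|u|_i$ for $i\le j-1$. By
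(T), it also applies to their products with the derivatives of coefficients
that accompany them in the Leibniz rule.

{\em Step 1: Commutators. }
Write $\alpha_\nu=(\eta_\nu)^\flat+e_\nu$ and $p_\nu=wq_\nu+\kappa_1u_\nu+n_\nu$. Then
\begin{equation}\label{eq:e}
   |e_\nu|\le E\quad\text{for }|\nu|<j,\qquad
   |e_\nu|\lesssim|\eta|_{j-1}+|u|_j+E\quad\text{for }|\nu|=j.
\end{equation}
Let $|\nu|=j$. We have $n_\nu=[\p^\nu,w]q+[\p^\nu,\kappa_1]u$, and
$|q-\bar q|_i\lesssim|\alpha|_{i+1}+|a|_i$ by~\eqref{eq:comp}. In $[\p^\nu,w]q$
the derivatives of $q$ of orders $j-1$ and $j-2$ come with the factors
$w'=O(t^3)$ and $w''=O(t^2)$. It follows that
\begin{equation}\label{eq:errors}
   \sqrt w\,|e_\nu|+w|a_\nu|+|n_\nu-\bar n_\nu|\lesssim t\sqrt\cD+E,\qquad
   \sqrt w\,|\alpha|_j\lesssim\sqrt\cD+E.
\end{equation}

{\em Step 2: The flux. }
Put $I_\nu:=\int_Tp_\nu u_\nu$ and $I:=\sum_{|\nu|=j}I_\nu$. Since
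$\dv\xi_\nu=0$, we have $I_\nu'=\int_Tdp_\nu(\xi_\nu)$. So~\eqref{eq:collar} gives
$$
   wI_\nu'=I_\nu-\int_T\bigl(w\,\alpha_\nu(\eta_\nu)+\kappa_1u_\nu^2+(n_\nu-wa_\nu)u_\nu\bigr).
$$
As $\bar u_\nu=0$, we may replace $n_\nu$ by $n_\nu-\bar n_\nu$. For the same reason
$|I|\lesssim|\alpha|_j|u|_j$ by~\eqref{eq:comp}. Hence~\eqref{eq:errors} yields,
for some $c>0$ and small $t_j$,
\begin{equation}\label{eq:I}
   wI'\le I-c\cD+E^2,\qquad |w'I|\lesssim t\cD+E^2.
\end{equation}

{\em Step 3: A function whose derivative cancels the flux. }
On each torus $T$ let $Z_\nu$ be the tangent vector field which minimizes
$Q_\nu:=\int_TG(Z_\nu,Z_\nu)$ subject to
$$
   \dv Z_\nu=-Vu_\nu,\qquad\bar Z_\nu=0.
$$
The $1$-forms on $T$ which annihilate all divergence free fields of average
zero are precisely the closed ones. So $Z_\nu^\flat|_T$ is closed, and $Z_\nu$ is
smooth in all variables by ellipticity. Moreover, $\sqrt{Q_\nu}$ is comparable
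to the $H^{-1}(T)$-norm of $Vu_\nu=d\psi(\eta_\nu)$. By~\eqref{eq:comp},
\begin{equation}\label{eq:aZ}
   \int_T\alpha_\nu(Z_\nu)=\int_TKp_\nu\,Vu_\nu=-I_\nu.
\end{equation}
Put $Q:=\sum_{|\nu|=j}Q_\nu$. The tangent field
$\eta_\nu^T:=\eta_\nu-(Vu_\nu)\p_\psi$ has average zero and divergence
$-\p_\psi Vu_\nu$. We claim that for $j\ge1$
\begin{equation}\label{eq:Qeta}
   \sqrt Q\lesssim|\eta|_{j-1}\lesssim\sqrt Q+E.
\end{equation}
The first inequality holds because each derivative of order $j$ of $Vu$ is a
sum of tangential derivatives of components of the $\eta_\nu$ with $|\nu|=j-1$.
For the second one, let $|\nu|=j-1$ and $\p^{\hat\nu}:=\p_\psi\p^\nu$. Then
$\eta_\nu^T-Z_{\hat\nu}$ is divergence free of average zero, so
$\int_T\alpha_\nu(\eta^T_\nu-Z_{\hat\nu})=0$. This gives
$|\eta_\nu|\lesssim|Z_{\hat\nu}|+|Vu_\nu|+|e_\nu|$. Finally, $|Vu_\nu|$ is bounded
by the $H^{-1}(T)$-norms of the tangential derivatives of $Vu_\nu$, hence by
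$\sqrt Q$. This proves~\eqref{eq:Qeta}.

Now let $|\nu|=j$. The field $\eta_\nu^T-\p_\psi Z_\nu$ is also divergence free of
average zero, so
$$
   Q_\nu'=2\int_TG(Z_\nu,\eta_\nu)+2\int_T(\dv Z_\nu)\,G(Z_\nu,\p_\psi)+O(Q_\nu).
$$
Let $Y$ be the $G$-orthogonal projection of $\p_\psi$ to $T$. Since $Z_\nu^\flat|_T$
is closed, the covariant derivative of $Z_\nu$ on $T$ is symmetric. So the second
integral equals
$$
   -\int_TZ_\nu\bigl(G(Z_\nu,Y)\bigr)=-\frac12\int_TY\bigl(G(Z_\nu,Z_\nu)\bigr)+O(Q_\nu)=O(Q_\nu).
$$
By~\eqref{eq:aZ} the first integral equals $-I_\nu-\int_Te_\nu(Z_\nu)$.
Using~\eqref{eq:e} and~\eqref{eq:Qeta} we obtain
$Q'\le-2I+CQ+C\sqrt Q\,(|u|_j+E)$. Together with~\eqref{eq:I} this gives, for
small $t_j$,
\begin{equation}\label{eq:gronwall}
   (Q+2wI)'\le CQ-c\cD+E^2.
\end{equation}

{\em Step 4: A lower bound for the flux. }
By~\eqref{eq:I} we have $(\sigma I)'\le\frac\sigma w(E^2-c\cD)$. We claim that
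\begin{equation}\label{eq:lower}
   -\sigma I(\psi)\le\int_\psi^{\psi_1}\frac\sigma wE^2.
\end{equation}
For $j=0$, the function $\sigma|I|/\sqrt w\lesssim\sigma|\alpha||u|/\sqrt w$ is
integrable because $U\in H$, whereas $1/\sqrt w$ is not. So $\sigma I\to0$ along a
sequence $\psi\to\psi_1$, and~\eqref{eq:lower} follows. For $j\ge1$,
relations~\eqref{eq:aZ},~\eqref{eq:Qeta} and~\eqref{eq:errors} give
$w|I|\lesssim w|\alpha|_j|\eta|_{j-1}\lesssim(\sqrt\cD+E)E$. So for any cutoff function
$\zeta$ with values in $[0,1]$ we get
$$
   (\zeta^2\sigma I)'\le\frac\sigma w\,(1+\zeta'^2)E^2,
$$
with $E$ independent of $\zeta$. Take $\zeta=0$ for $t\le\eps$, $\zeta=1$ for
$t\ge2\eps$ and $|\zeta'|\le2/\eps$, integrate, and let $\eps\to0$. Since $\sigma/w$
vanishes to infinite order at $\psi_1$, we again obtain~\eqref{eq:lower}.

As $\sigma/w$ is decreasing on the collar,~\eqref{eq:lower} implies
$wI\ge-C_1T_j^2$.

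{\em Step 5: Conclusion. }
By Step 4 the function $\Psi:=Q+2wI+2C_1T_j^2$ satisfies $\Psi\ge Q$.
So~\eqref{eq:gronwall} gives $\Psi'+c\cD\le C\Psi+E^2$. By
Lemma~\ref{lem:interior} we have $\Psi\lesssim T_j^2$ at some point with
$t\in[t_j/2,t_j]$. Gronwall's inequality yields
$\sup Q+\int\cD\,d\psi\lesssim T_j^2$ from this point to the boundary. In view
of~\eqref{eq:Qeta}, this completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By Lemmas~\ref{lem:interior} and~\ref{lem:boundary} and the Sobolev
inequality, $\eta$, $u$ and $\xi=K\eta$ are smooth on $N$ and satisfy the required
estimates. By~\eqref{eq:comp} the same holds for $p-\bar p$ on the collar. The
average of $p$ satisfies $\bar p-w\bar p'=\ol{\kappa_1u}-w\bar a$. Adding a
multiple of $1/\sigma$ to $p$, we arrange that $\bar p$ is the solution in
Lemma~\ref{lem:ode}. Now~\eqref{eq:comp} gives the estimates for $q$ on the
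collar. On the rest of $N$ they follow from the equations which define
$d(\sigma p)$ and $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:persist}]
We use the implicit function theorem with quadratic error, which goes back to
Zehnder~\cite{Ze75}, in the form of~\cite[Theorem III.3.3.1]{Ham82}:

{\em Let $\cF(a,v)$ be a smooth tame map between tame Fr\'echet spaces, defined
near a zero $(a_0,v_0)$. Suppose there are smooth tame families $R(a,v)$ of
linear maps and $\mathcal Q(a,v)$ of bilinear maps with
$D_v\cF\,Rf=f+\mathcal Q(\cF(a,v),f)$. Then there is a smooth map $a\mapsto v(a)$
near $a_0$ with $v(a_0)=v_0$ and $\cF(a,v(a))=0$.}

We take $a=(g,\mu)$, $v=(\phi,\kappa,W)$, and the smooth tame map $\cF=(F,J)$
with values in $\cY\times C^\infty(N)$. The space $\cY$ is tame, being the image of
the tame projection $\Pi f:=f-\frac12(\bar f-\iota^*\bar f)$, where
$\iota(x,y,z):=(x,-y,-z)$.

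The solution operator of Proposition~\ref{prop:linear} inverts a smooth tame
family of linear maps and satisfies tame estimates. It is continuous in $\fm$
by the resolvent identity, and hence smooth tame
by~\cite[Theorem II.3.1.1]{Ham82}. Given $(f,f_1)\in\cY\times C^\infty(N)$, let
$\xi_1:=(\int_0^xf_1\,dx)\p_x$, so that $\dv\xi_1=f_1$. Apply
Proposition~\ref{prop:linear} to $f-\cL(\xi_1,0)$ and $\ell=0$, and add $\xi_1$ to the
resulting vector field. This defines $R$. By Lemma~\ref{lem:lin} the error is
$\bigl(\Pi(L_\xi F+i_\eta dKF),\xi J\bigr)$, which is bilinear in $(F,J)$ and
$(f,f_1)$.
\end{proof}

\section{The second variation of the straight tube}\label{sec:tube}

For $z$-invariant data the form $B$ decomposes according to the frequency $k$ in
$z$. We will treat $k$ as a continuous parameter in
$$
   \Omega:=(\R\setminus\Z)\cup\{0\}.
$$
Consider a complex pair $U=(\eta,u)$ on $D\times\R$ for which $u$ and the
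components $\eta^r,\eta^\theta,\eta^z$ in the Euclidean orthonormal polar frame
are functions of $r$ times $e^{i(m\theta+kz)}$. We call it a {\em mode} and put
$\om:=m+k$. If $U=U(\xi)$ for a divergence free $\xi$ of the same form and
$(m,k)\ne(0,0)$, then $\eta=i\om\xi$ and
\begin{equation}\label{eq:mode}
   \eta^r=\frac{i\om u}{r},\qquad
   \begin{cases}\om u_r+m\eta^\theta+kr\eta^z=0&\text{if }m\ne0,\\
   u_r+r\eta^z=0&\text{if }m=0.\end{cases}
\end{equation}
Here subscripts denote derivatives. We impose~\eqref{eq:mode} for $m=k=0$ as
well. As free variables we take the radial functions $(u,\eta^z)$ for $m\ne0$,
and $(u,\eta^\theta)$ for $m=0$. For each $k$, a finite collection of such
functions, smooth and compactly supported in $\{0<\psi<\psi_1\}$, defines a
sum of modes $U$. Let $\|U\|_k^2:=\int_D\sigma(|\eta|^2+|u|^2/w)$, and let
$\cE=\bigoplus_m\cE_m$ be the completion of the space of free variables with
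respect to $\|\ \|_0$.

The relation between $u,\eta^\theta,\eta^z$ has real coefficients. So in estimates
for a single mode we may take these radial functions to be real.

\begin{lemma}\label{lem:modes}
(a) The norms $\|\ \|_k$ on $\cE$ are equivalent, locally uniformly in
$k\in\Omega$, and they control $\int_D\sigma|u|^2/r^2$.

(b) For $0\ne k\in\Omega$, the pairs $U(\xi)$ of smooth divergence free fields
on $D\times\R$ with $L_{\p_z}\xi=ik\xi$ form a dense subspace of $\cE$. For $k=0$ they
form a dense subspace of $\bigoplus_{m\ne0}\cE_m$.

(c) For $k\in\Omega$, the Hermitian form associated with
$\int_D\sigma\,u\,d\theta(\eta)$ is compact on $\cE$. It is bounded by $C\|U\|_k^2$ with
$C$ independent of $k$.
\end{lemma}

\begin{proof}
(a) For $m\ne0$ and $k$ in a compact subset of $\Omega$, the ratio $|\om/m|$ is
bounded above and below. So $\|U\|_k^2$ is comparable to
$\int_D\sigma(m^2u^2/r^2+u_r^2+(\eta^z)^2+u^2/w)$. For $m=0$ only $\eta^r$ depends on
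$k$, and $u_r=-r\eta^z$ gives $|u|\lesssim r\|U\|_0$ near $r=0$.

(b) Compactly supported free variables come from $\xi=\eta/(i\om)$. Conversely,
a mode of a smooth field has $u=O(r)$, and $u=O(r^2)$ if $m=0$. Together with
the decay of $\sigma$, this allows us to approximate its free variables by cutting
them off near $r=0$ and near $\p D$.

(c) The form is diagonal in $m$, and up to a factor it equals
$\int\sigma u\eta^\theta dr$ on a mode. This is $\lesssim\|U\|_k^2/|\om|$
by~\eqref{eq:mode}. For $m\ne0$, integration by parts gives
\begin{equation}\label{eq:cross}
   \int\sigma u\eta^\theta dr=-\int\sigma\Bigl(\frac{\om}{2m}\frac{u^2}{w}+\frac km\,u\eta^z\Bigr)r\,dr.
\end{equation}
This provides the uniform bound for $|\om|\le1$ and $m\ne0$. For $m=0$ the bound follows
from $|u|\lesssim r\|U\|_0\le r\|U\|_k$.

Since $|\om|\to\infty$ as $|m|\to\infty$, it suffices to prove compactness on each
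$\cE_m$. Integrating $(\sigma/w)'u^2=-(1+w')\sigma u^2/w^2$ by parts shows that
$\int\sigma u^2/w^2\lesssim\|U\|_0^2$ near $\p D$. With Rellich's theorem and (a), this
implies that $U\mapsto u$ is compact from $\cE_m$ to $L^2(D,\sigma/w)$. For $m\ne0$ we
conclude by~\eqref{eq:cross}, and for $m=0$ we use again $|u|\lesssim r\|U\|_0$.
\end{proof}

For $z$-invariant data, formula~\eqref{eq:B} with integration over $D$ thus
defines bounded Hermitian forms $B_k$ on the fixed space $\cE$. They are
polynomial in $k$ and smooth in the data. For the straight tube we have
$b=2\,d\theta$ and $\kappa_1/w-\bar\kappa'=1/w$. So on a real mode, dropping a factor
$2\pi$,
\begin{equation}\label{eq:B0}
   B_k(U,U)=\int\sigma\Bigl(|\eta|^2+\frac{4u\eta^\theta}{r}+\frac{u^2}{w}\Bigr)r\,dr.
\end{equation}

We recall the {\em reduction} of a smooth family of essentially coercive forms
near a parameter value at which the kernel is $\cE^0$. The nearby forms are
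invertible on $(\cE^0)^\perp$. Eliminating this component (i.e., taking the
Schur complement) leaves a smooth family $S$ of Hermitian forms on $\cE^0$,
whose kernels have the same dimensions as those of the original forms.

\begin{prop}\label{prop:tube}
The forms $B_k$, $k\in\Omega$, of the straight tube have the following
properties.

(a) Each $B_k$ is essentially coercive, and there is $c>0$ such that
$B_k(U,U)\ge c\|U\|_k^2$ for all $k$ outside a compact subset of $\Omega$.

(b) $B_k$ is degenerate for only finitely many $k$, and at each of them the
determinant of the reduction vanishes to finite order.

(c) The kernel of $B_0$ is spanned by $U(\p_x)$ and $U(\p_y)$, and the
determinant of the reduction at $k=0$ vanishes exactly to order $6$.
\end{prop}

\begin{proof}
(a) Essential coercivity follows from~\eqref{eq:B0} and
Lemma~\ref{lem:modes}(c). For the lower bound we consider three kinds of
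modes.

{\bf Case 1: }$|\om|\ge3$.

Then $|4u\eta^\theta/r|\le\frac43|\eta^r||\eta^\theta|\le\frac23|\eta|^2$.

{\bf Case 2: }$m\ne0$ and $|\om/m|$ is sufficiently small.

By~\eqref{eq:mode},
$$
   \frac{\eta^\theta}{r}=\frac{r\eta^\theta+\eta^z}{1+r^2}-\frac\om m\cdot\frac{u_r/r+\eta^z}{1+r^2}.
$$
After an integration by parts, the second term contributes
$O(|\om/m|)\|U\|_k^2$ to~\eqref{eq:B0}. The first term is bounded by
$|\eta|/\sqrt{1+r^2}$. By~\eqref{eq:profile} we have $4w\le\gamma^2(1+r^2)$ for some
$\gamma<1$, hence $4|u||\eta|/\sqrt{1+r^2}\le\gamma(|\eta|^2+u^2/w)$. This gives a
uniform lower bound.

{\bf Case 3: }The remaining modes.

For large $|k|$ there are none. So it remains to consider $k$ near one of
finitely many nonzero integers $k_0$, and for each of them finitely many $m$
with $m+k_0\ne0$. On such an $\cE_m$ the norm and the form extend continuously to
$k=k_0$, and the form remains essentially coercive. Hence it suffices to show
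that it is positive definite for $k=k_0$. For $|\om|\ge2$ this follows as in
Case 1. By the symmetry $(m,k)\mapsto(-m,-k)$ we may assume $m\ge0$, and we are
left with
$$
   m=0;\qquad m\ge1,\ \om=-1;\qquad m\ge2,\ \om=1.
$$
Put $s:=r^2$ and $\Theta:=m^2+k^2s$. The minimum of~\eqref{eq:B0} over
$\eta^\theta,\eta^z$ for given $u$ is
\begin{equation}\label{eq:N}
   \cN(u)=\int\Bigl(\frac{4\sigma(\om su_s-mu)^2}{\Theta}+\bigl((\om^2-4)\sigma-2s\sigma_s\bigr)u^2\Bigr)\frac{ds}{2s},
\end{equation}
where for $m=0$ the first term is $4\sigma su_s^2$. The inequality
in~\eqref{eq:profile} says that $\rho:=-\sigma_s/\sigma-2/(1+s)$ is positive. For $m=0$
and any $k$, the substitution $u=sv$ gives
\begin{equation}\label{eq:m0}
   \cN(u)=\int\sigma\Bigl(2s^2v_s^2+\bigl(\frac2{1+s}+(2+s)\rho+\frac{k^2}2\bigr)sv^2\Bigr)ds.
\end{equation}
For $m\ge1$ we expand the square in~\eqref{eq:N} and integrate the mixed term
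by parts. The result is
$\cN(u)=\int\sigma\bigl(4\om^2s^2u_s^2/\Theta+\Gamma u^2\bigr)\frac{ds}{2s}$ with
$$
   \Gamma=\om^2-\frac{4\om^2s}{\Theta(1+s)}-\frac{4\om mk^2s}{\Theta^2}
   +s\rho\Bigl(2-\frac{4\om m}{\Theta}\Bigr).
$$
In the cases at hand $\Theta(1+s)\ge(m+|k|)^2s\ge9s$. Moreover
$\Theta^2\ge4m^2k^2s$ and $\Theta\ge m^2$. Thus $\Gamma\ge1-\frac49-\frac12>0$. So in
each case the form dominates the integral of $u^2$ against a positive weight.
Since it is also positive on nonzero elements with $u=0$, it is positive definite.

(b) On each component of $\Omega$ the $B_k$ are an analytic family of Fredholm
forms, invertible near the ends by (a). So (b) follows from (a) and the analytic
Fredholm theorem.

(c) The form $B_0$ is positive definite on $\cE_m$ for $|m|\ge2$ because
$|\om|\ge2$, and for $m=0$ by~\eqref{eq:m0}. For $m=1$,
formula~\eqref{eq:N} reads
$$
   \cN(u)=\int\Bigl(\frac{\sigma(\om ru_r-2u)^2}{1+k^2r^2}+\bigl((\om^2-4)\sigma-r\sigma_r\bigr)u^2\Bigr)\frac{dr}r,
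   \qquad\om=1+k.
$$
For $k=0$ and $u=rv$ this equals $\int\sigma r^3v_r^2\,dr$. So $B_0$ is nonnegative on
$\cE_1$, with kernel spanned by the element with $u=r$, which is
$U(\p_x+i\p_y)$. For any $k$, integration by parts gives for the associated
bilinear form
$$
   \cN(r,\wt u)=-k^2\int\Bigl(r\sigma_r\wt u+\frac{(k-1)\sigma r^2(\om r\wt u_r-2\wt u)}{1+k^2r^2}\Bigr)dr.
$$
Let $U_k\in\cE_1$ be the minimizer with $u=r$. It depends smoothly on $k$, and
$B_k(U_k,\wt U)=\cN(r,\wt u)=O(k^2)\|\wt U\|_0$. Hence the reduction of
$B_k|_{\cE_1}$ is $(1+O(k))B_k(U_k,U_k)+O(k^4)$. Moreover,
$$
   B_k(U_k,U_k)=k^2\int\sigma(2r-r^3)dr+2k^3\int\sigma r^3dr+O(k^4).
$$
The first integral equals $2\int\sigma(1-\psi)d\psi=0$. So the reduction on
$\cE_1$ vanishes exactly to order $3$. By symmetry the same holds on $\cE_{-1}$.
\end{proof}

\section{Construction of a nondegenerate ring}\label{sec:ring}

For $(\Lambda,\delta)$ near $(1,0)$ consider on $\wt D\times\R$ the metric
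$$
   g_{\Lambda,\delta}:=dx^2+dy^2+(\Lambda+\delta x)^2dz^2
$$
with its volume form. If $\delta\ne0$ and $z$ is taken modulo $2\pi/\delta$, then
this is a solid torus of revolution in Euclidean $\R^3$. The distance from
the axis is $|\Lambda/\delta+x|$, the angle is $\delta z$, and the height is $y$.

\begin{lemma}\label{lem:bend}
For $\delta$ near $0$ there is a smooth family of $z$-invariant solutions
$(\phi_\delta,\kappa_\delta)$ for metrics $g_{\Lambda(\delta),\delta}$, which is the straight
tube for $\delta=0$. For small $\delta\ne0$, the kernel of $B$ in the invariant setting
is spanned by $U(\phi_\delta^*\p_y)$.
\end{lemma}

\begin{proof}
We work in the invariant setting. By Proposition~\ref{prop:tube} the straight
tube is regular, and we can take $\cW={\rm span}(x,y)$.
Proposition~\ref{prop:persist} provides $\phi$, $\kappa$ and $W=W_1x+W_2y$ depending
smoothly on $(\Lambda,\delta)$. We apply~\eqref{eq:virial} to the pullbacks of the
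volume preserving fields $\p_y$ and $(\Lambda+\delta x)^{-1}\p_x$. Writing
$\phi=(\phi^x,\phi^y,\phi^z)$, we get $W_2=0$ and
\begin{equation}\label{eq:tension}
   W_1\int_N\frac{\sigma}{\Lambda+\delta\phi^x}=-\delta\,\tau(\Lambda,\delta),\qquad
   \tau:=\int_N\sigma\Bigl((V\phi^z)^2-\frac{(V\phi^x)^2}{(\Lambda+\delta\phi^x)^2}\Bigr).
\end{equation}
By~\eqref{eq:profile} we have $\tau(1,0)=\int_N\sigma(1-y^2)=0$.

For $\delta=0$ we have $W=0$, and there is also the explicit family of solutions
$\phi=(x/\sqrt\Lambda,y/\sqrt\Lambda,z)$, $\kappa=\kappa_0/\Lambda$. By Lemma~\ref{lem:lin}, the
derivatives of the two families at $\Lambda=1$ differ by a divergence free field $\xi$
with $U(\xi)\in\ker B$. So $\xi$ is the sum of a translation and a torus invariant
field tangent to the tori. Neither summand changes $\tau$ to first order.
Therefore
$$
   \p_\Lambda\tau(1,0)=\p_\Lambda\big|_{\Lambda=1}\int_N\sigma(1-\Lambda^{-3}y^2)>0.
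$$
The implicit function theorem gives $\Lambda(\delta)$ with $\tau=0$, and hence with
$W=0$.

Now let $\delta\ne0$ be small. By Lemma~\ref{lem:lin}, pullbacks of Killing fields
give elements of $\ker B$, and $U(\phi_\delta^*\p_y)\ne0$. Translation by $a$ in the
$x$-direction pulls $g_{\Lambda,\delta}$ back to $g_{\Lambda+\delta a,\delta}$. Composing the
embedding for the parameters $(\Lambda(\delta)+\delta a,\delta)$ with this translation, we
obtain a family of triples satisfying $F=J=0$ for the fixed metric
$g_{\Lambda(\delta),\delta}$. Its derivative at $a=0$ satisfies
$B(U,\cdot)=-\la\dot W,\cdot\ra$, where $\dot W$ is a nonzero multiple of $x$
by~\eqref{eq:tension}. So $\la x,\cdot\ra$ vanishes on $\ker B$. By unique
solvability of~\eqref{eq:weak}, the functional $\la y,\cdot\ra$ is then injective
on $\ker B$, which thus has dimension one.
\end{proof}

From now on $z$ has period $2\pi/\delta$, so that $(\phi_\delta,\kappa_\delta)$ is an
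axisymmetric solution in Euclidean space. We call it the {\em ring} of slope
$\delta$.

\begin{prop}\label{prop:ring}
For almost every sufficiently small $\delta>0$, the number $\delta$ is Diophantine,
the ring is regular in the general setting, and $\ker B$ consists of the pairs
$U(\phi_\delta^*Y)$ for the Euclidean Killing fields $Y$.
\end{prop}

\begin{proof}
Let $B_{k,\delta}$ be the forms on $\cE$ associated with the solutions in
Lemma~\ref{lem:bend}. They are smooth in $(k,\delta)$. Since
$b-\beta_1(0)d\theta$ is smooth, Lemma~\ref{lem:modes}(c) gives
$$
   |B_{k,\delta}(U,U)-B_{k,0}(U,U)|\le C|\delta|\,\|U\|_k^2\qquad\text{for all }k\in\Omega.
$$
Let $\delta$ be irrational. By Lemma~\ref{lem:modes}(b), the form $B$ on $H\otimes\C$ is,
up to a factor, the orthogonal sum of the forms $B_{n\delta,\delta}$ for
$n\in\Z\setminus\{0\}$ and of the invariant part
$B_{0,\delta}|_{\bigoplus_{m\ne0}\cE_m}$. For small $\delta$,
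Proposition~\ref{prop:tube}(a) shows that all summands are essentially
coercive, and that all but finitely many are uniformly coercive. Since
$\kappa_\delta>0$ on $\p N$, the ring is regular.

The kernel of the invariant part was found in Lemma~\ref{lem:bend}. For small
$\delta$, the other summands can be degenerate only if $n\delta$ lies in an
arbitrarily small neighbourhood of one of the finitely many values $k_*$ in
Proposition~\ref{prop:tube}(b). Let $S(k,\delta)$ be the reduction of $B_{k,\delta}$
at $(k_*,0)$.

{\bf Case 1: }$k_*\ne0$.

If $\det S(\cdot,0)$ vanishes to order $l$ at $k_*$, then
$(k\p_k+\delta\p_\delta)^l\det S\ne0$ on a small disk around $(k_*,0)$. By Rolle's
theorem, each line $\{k=n\delta\}$ contains at most $l$ zeroes of $\det S$ in this
disk. So after excluding countably many $\delta$, this case contributes nothing to
the kernel.

{\bf Case 2: }$k_*=0$.

Here $S$ is a $2\times2$ matrix. We will see that the Euclidean motions account
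for all zeroes of its determinant. For $\delta\ne0$, the translations
perpendicular to the axis and the rotations which tilt it provide two complex
Killing fields of frequency $k=\delta$, and two of frequency $k=-\delta$. The map
$\xi\mapsto U(\xi)$ is injective at these frequencies because $\om\ne0$. By
Lemma~\ref{lem:lin} and Lemma~\ref{lem:modes}(b), the kernel of $B_{\pm\delta,\delta}$
has dimension at least two. Thus $S$ vanishes on the lines $\{k=\pm\delta\}$, and
$$
   S=(k^2-\delta^2)S_1
$$
for a smooth matrix function $S_1$.

Next let $\xi:=\phi_\delta^*\p_y$. We claim that $U(\xi)$ lies in the kernel of
$B_{0,\delta}$ on all of $\cE$. It only remains to test it against a compactly
supported $\wt U\in\cE_0$, for which $\wt\eta$ is torus invariant and tangent to the
tori. With $q:=-\xi\kappa$ we have $\cL(\xi,q)=0$. Put $\alpha:=\eta^\flat+ub$.
Averaging the $d\psi$-component of~\eqref{eq:L} and inserting the result
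into~\eqref{eq:B} gives
$$
   B_{0,\delta}(U(\xi),\wt U)=\int_D\sigma\bigl(\bar\alpha(\wt\eta)+(\bar p/w-\bar p')\wt u\bigr).
$$
Since $\xi$ is a Killing field of $G$, we have $\eta^\flat=-L_\xi\lambda$.
So~\eqref{eq:dlambda} shows that $\alpha=-d(\lambda(\xi))$ on each torus, and
$\bar\alpha(\wt\eta)=0$. Moreover,~\eqref{eq:force} gives
$p=\sigma^{-1}\xi P=-G(\nabla_VV,\xi)=-V(\lambda(\xi))$, so $\bar p=0$. This proves the
claim, and it follows that $\det S_1(0,\delta)=0$.

Complex conjugation intertwines $B_{k,\delta}$ and $B_{-k,\delta}$, so $\det S_1$ is even
in $k$ and hence divisible by $k^2$. Altogether,
$$
   \det S(k,\delta)=k^2(k^2-\delta^2)^2f(k,\delta)
$$
for a smooth function $f$, and $f(0,0)\ne0$ by Proposition~\ref{prop:tube}(c).
Thus near the origin $B_{n\delta,\delta}$ is nondegenerate for $|n|\ge2$. For
$n=\pm1$ its kernel has dimension exactly two, so it consists of Killing
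fields.

Since almost every number is Diophantine, the proposition follows.
\end{proof}

\section{Placing the ring in a closed manifold}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\delta$ as in Proposition~\ref{prop:ring}. We regard $\wt N$ as a subset of
oriented Euclidean space $\R^3$, and we choose a space $\cW$ for the ring as in
Proposition~\ref{prop:persist}.

{\em Step 1: A family of embeddings. }
Let ${\rm Fr}$ be the set of conformal linear maps $A:\R^3\to T_aM$, $a\in M$, which
pull $\mu$ back to the Euclidean volume form. This is a principal $SO(3)$-bundle
over $M$, and hence a closed manifold. The metric $A^*g$ is a multiple $c(a)>0$ of
the Euclidean one. For $A\in{\rm Fr}$ and small $\eps>0$ define on $\wt N$
$$
   e_{A,\eps}(v):=\exp_a(\eps Av),\qquad
   g_{A,\eps}:=\frac{e_{A,\eps}^*g}{\eps^2c(a)},\qquad
   \mu_{A,\eps}:=\frac{e_{A,\eps}^*\mu}{\eps^3}.
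$$
The family $(g_{A,\eps},\mu_{A,\eps})$ extends smoothly to $\eps=0$, where it is
Euclidean. Proposition~\ref{prop:persist} provides triples
$(\phi_{A,\eps},\kappa_{A,\eps},W_{A,\eps})$ with $F=J=0$, which are smooth in
$(A,\eps)$ and equal to $(\phi_\delta,\kappa_\delta,0)$ for $\eps=0$. The embeddings
$\Phi_A:=e_{A,\eps}\circ\phi_{A,\eps}$ satisfy $\Phi_A^*\mu=\eps^3\mu_0$, and their images
have diameter $O(\eps)$.

{\em Step 2: Choice of the frame. }
For fixed $\eps$, let $A$ be a minimum on ${\rm Fr}$ of the energy
$$
   \mathbf E(A):=\frac12\int_N\sigma\,(\Phi_A^*g)(V,V).
$$
For $\dot A\in T_A{\rm Fr}$, write the derivative of $\Phi_A$ in the direction $\dot A$
as $d\Phi_A(\xi_{\dot A})$. The field $\xi_{\dot A}$ is divergence free because
$\Phi_A^*\mu$ does not depend on $A$. So~\eqref{eq:virial} gives
\begin{equation}\label{eq:crit}
   0=d\mathbf E(\dot A)=-\eps^2c(a)\,\la W_{A,\eps},U(\xi_{\dot A})\ra.
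\end{equation}
The derivatives of $\phi_{A,\eps}$ with respect to $A$ are $O(\eps)$. Hence, if $\dot A$
is the vertical vector generated by an infinitesimal rotation $Y$, then
$\xi_{\dot A}\to\phi_\delta^*Y$ as $\eps\to0$. If $Y$ is a constant vector field and
$\dot A$ is the horizontal lift of $\eps AY$ for a fixed connection on ${\rm Fr}$, then
again $\xi_{\dot A}\to\phi_\delta^*Y$. In both cases the convergence is uniform in $A$.

By Proposition~\ref{prop:ring} and the choice of $\cW$, the functionals
$\la\,\cdot\,,U(\phi_\delta^*Y)\ra$ span $\cW^*$. So for small $\eps$ the functionals
$\la\,\cdot\,,U(\xi_{\dot A})\ra$ span $\cW^*$ as well, and~\eqref{eq:crit} implies
$W_{A,\eps}=0$. By~\eqref{eq:force}, the vector field $X=(\Phi_A)_*(\sqrt\sigma V)$ and
the pressure $-\eps^2c(a)\,(\sigma w\kappa_{A,\eps})\circ\Phi_A^{-1}$, extended by zero, are a
smooth solution of~\eqref{eq:euler} on $M$.

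{\em Step 3: The Bernoulli function. }
We have $h\circ\Phi_A=\eps^2c(a)\,\sigma h_1$ with $h_1:=\frac12\lambda(V)-w\kappa$. Since $h$
is invariant under the flow and $\delta$ is irrational, $h_1$ is a function of $\psi$,
and $(\sigma h_1)'=\frac\sigma w(wh_1'-h_1)$. For the straight tube,
$$
   wh_1'-h_1=2w-\tfrac12(1+2\psi),
$$
which is negative on $[0,\psi_1]$ by~\eqref{eq:profile}. This persists for small
$\delta$ and $\eps$, and the proof is complete.
\end{proof}

\end{document}
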